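\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\zf}{\mathfrak{z}}
\newcommand{\ebf}{\mathbf{e}}
\newcommand{\Tbf}{\mathbf{T}}
\newcommand{\SL}{\mathrm{SL}}
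\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\chh}{\widehat{\mathrm{ch}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}
\title{Enhanced Values of Quadratic $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree at least three with exactly one complex place. Suppose the $L$-function of a quadratic character of $K$ has a simple zero at a negative integer. We show that a partial derivative of the associated Shintani $L$-function is then the complex regulator of a class in algebraic $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}
The class number formula and Borel's theorem \cite{Borel77} express leading terms of zeta functions through regulators. At a complex place, a regulator is only one half of a complex number. For a unit, the other half is its argument. On $K_{2m-1}(\Cb)$, Borel's regulator is proportional to the imaginary part of the Cheeger--Chern--Simons class $\chh_m$, which takes values in $\Cb/\Qb$. When $m = 2$, the two halves give the volume and the Chern--Simons invariant of a hyperbolic $3$-manifold. It is natural to look for a refinement of the $L$-value that sees both.

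For imaginary quadratic fields, Zagier and Gangl \cite{ZG00} defined such enhanced zeta values and conjectured that they are complex regulators. Sato \cite{Sato19} identified them with partial derivatives of a two-variable Shintani $L$-function at $(1-m, 1-m)$ and extended the conjecture to ray classes. For fields of higher degree with one complex place, the case $m = 1$ concerns the argument of a Stark unit. It is the subject of conjectures by Charollois and Darmon \cite{CD08}, Ren and Sczech \cite{RS09}, Bergeron, Charollois and Garc\'ia \cite{BCG23}, and Morain \cite{Morain26}.

Here we treat the corresponding problem for $m \ge 2$ over an arbitrary field $K$ of degree $n \ge 3$ with one complex place. Let $\eta$ be the character of a quadratic extension $H/K$ such that $L(s, \eta)$ has a simple zero at $s = 1-m$. Following Sato, we attach to it a partial derivative $\hat L(1-m, \eta)$ with real part $\frac12 L'(1-m, \eta)$. We will prove that
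$$
\hat L(1-m, \eta) \equiv 2\pi i \, \chh_m(\zf) \pmod{2 \pi i \Qb}
$$
for a unique $\zf$ in the $\eta$-part of $K_{2m-1}(H) \otimes \Qb$. This applies, for instance, to $H = K(\sqrt{-1})$ and every odd $m \ge 3$. The real part of the formula is Borel's theorem, and the new content is the imaginary part. We know of no earlier result in the literature on enhanced values with $n \ge 3$ and $m \ge 2$.

The conjectures in \cite{ZG00, Sato19} are stated for $n = 2$ and in terms of Bloch groups. What we prove is their $K$-theoretic extension to higher degree, for quadratic characters. Our method does not apply to characters of higher order.

The proof compares two real-analytic modular forms of weight $mn$. The first is a theta integral for $\GL_n$, taken over a chain that bounds the cycle of units of $K$. Its constant term gives the imaginary part of $\hat L$. The second is a theta integral for an orthogonal group, and its constant term is a Chern--Simons invariant. We arrange that the two forms have the same non-holomorphic part. The remaining Fourier coefficients are intersection numbers, so the constant terms agree modulo $\Qb$. This gives Theorem \ref{thm:main} at the end of the paper.

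The theta kernels are those of Kudla and Millson \cite{KM90} and of Bergeron, Charollois and Garc\'ia \cite{BCG20}, and their singular primitives come from Bruinier and Funke \cite{BF04}. Over $\Qb$, Li \cite{Li17} obtained an Eisenstein series with $\log\Gamma$ in its constant term by integrating a preimage of a theta kernel under the $\xi$-operator over a split torus. Determining a constant term from the other coefficients is the method of Klingen and Siegel, which is applied to $p$-adic derivatives in \cite{DPV24}.

\section{Shintani $L$-Functions and Theta Lifts}
\label{sec:setup}
Write $n = r + 2$ with $r \ge 1$, and $V = K \otimes \Rb = \Cb \times \Rb^r$ with coordinates $x_0, \dots, x_r$ and the resulting orientation. Put $\Nm x = |x_0|^2 x_1 \cdots x_r$, $\langle x, y \rangle = \tr(xy)$ and $V^+ = \Cb^\times \times \Rb_+^r$. We write $\nu \gg 0$ for $\nu \in K \cap V^+$, and $U \cong \Zb^r$ for the group of units in $V^+$. Fix $m \ge 2$ and a quadratic extension $H/K$ whose character satisfies
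\begin{equation}
\label{eq:parity}
\eta_v(-1) = (-1)^m \quad \text{at every real place } v.
\end{equation}
This says exactly that $L(s, \eta)$ has a simple zero at $1-m$. As usual, $\ebf(z) = e^{2\pi i z}$, $\tau = u + iv$ and $q = \ebf(\tau)$.

\subsection{The Enhanced Value}
Choose a fundamental domain $\Dc$ for $U$ on $V^+$ that is a finite disjoint union of relatively open rational simplicial cones with closures in $V^+ \cup \{0\}$. One gets it by covering the compact space $V^+/\Rb_+U$ with small rational cones, removing overlaps and triangulating. The $U$-translates of these cones will be called \emph{cells}. By Dirichlet's unit theorem, there are $\lambda_j \in \Rb$ and a $U$-invariant function $\theta: V^+ \to \Rb$, continuous on each cell, with
$$
\theta(x) \equiv \arg x_0 - \sum_{j=1}^r \lambda_j \log x_j \pmod{2\pi}.
$$

Fix a proper ideal $\ff$ divisible by the conductor of $\eta$, and let $\cf$ run over integral representatives of the narrow ideal classes. Modulo $U$, the intersections of closures of cells have finitely many extremal rays. Fix an algebraic integer on each. As in \cite{CN79}, we choose an ideal $\lf$ of prime norm $\ell$, where $\ell$ does not divide the norms of these integers, of $\ff$, or of any $\cf$. Put $\alpha(\af) = \eta(\af)(1 - \ell \, \mathbf{1}_{\lf \mid \af})$ for integral $\af$ prime to $\ff$, and $\alpha(\af) = 0$ otherwise. Then
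$$
L_\alpha(s) := \sum_\af \frac{\alpha(\af)}{\Nm \af^{s}} = \epsilon(s) L(s, \eta), \quad
\epsilon(s) = (1 - \eta(\lf) \ell^{1-s}) \prod_{\mathfrak{p} \mid \ff} \Big(1 - \frac{\eta(\mathfrak{p})}{\Nm \mathfrak{p}^{s}}\Big),
$$
and $\epsilon(1-m) \in \Qb^\times$. The Shintani $L$-function is
$$
Z(s_1, s_2) := \sum_{\cf} \sum_{a \in \cf^{-1} \cap \Dc} \alpha(a\cf) \Nm(a \cf)^{-(s_1 + s_2)/2} e^{-i(s_1 - s_2) \theta(a)}.
$$
It is entire by Proposition \ref{prop:sum} below. We define
\begin{equation}
\label{eq:Lhat}
\hat L(1-m, \eta) := \frac{\partial_{s_1} Z(1-m, 1-m)}{\epsilon(1-m)} = \frac{\frac12 L_\alpha'(1-m) - iA}{\epsilon(1-m)},
\end{equation}
where $A \in \Rb$ is the value at $s = 1-m$ of $\sum_{\cf, a} \alpha(a\cf) \theta(a) \Nm(a\cf)^{-s}$.

For a given $\cf$, set $\Lambda = \ff \cf^{-1}$. Let $\Pc$ be the space of functions $\Lambda \to \Qb$ spanned by products of a polynomial and a function of mean zero on $\Lambda/\lf\Lambda$. By \eqref{eq:parity}, the function
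$$
\phi(a) := \alpha(a\cf) \Nm(\cf)^{m-1} \sgn(\Nm a)^m, \quad a \in \cf^{-1},
$$
is $\lf\Lambda$-periodic. It vanishes on $\Lambda$ and has mean zero on each coset of $\Lambda$.

A \emph{symbol} is a smooth function on $V$ with $\partial^\beta f = O((1 + |x|)^{c - |\beta|})$ for some $c$ and all $\beta$. A function on $\Lambda$ is \emph{tame} if it is a finite sum of terms $f \mathbf{1}_\Pi$, where $f$ is a symbol and $\Pi$ is either $V$ or a finite intersection of rational translates of cells.

\begin{prop}
\label{prop:sum}
Let $\varpi \in \Pc$, let $f$ be tame, and let $g$ be a Schwartz function with $g(0) = 1$. Then
$$
{\sum}^* \varpi f := \lim_{\eps \to 0} \sum_{x \in \Lambda} \varpi(x) f(x) g(\eps x)
$$
exists and is independent of $g$. It is continuous (resp.\ holomorphic) along bounded continuous (resp.\ holomorphic) families of symbols. It is rational for $f = \mathbf{1}_\Pi$ and zero for $f = 1$.
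\end{prop}

\begin{proof}
For $\Pi \neq V$, a triangulation writes $\Pi \cap \Lambda$ as a finite disjoint union of sets $x + \Nb v_1 + \dots + \Nb v_j$, where the $v_i$ are independent and lie on the extremal rays above. By the choice of $\lf$, we can take $v_i \in \Lambda \setminus \lf\Lambda$. Translation by such a vector is locally finite on $\Pc$, and its eigenvalues are nontrivial $\ell$-th roots of unity. So $\varpi(x) = \varpi'(x) - \varpi'(x - v_j)$ for some $\varpi' \in \Pc$. Summation by parts lowers the order of the symbol by one, at the cost of a sum with $j-1$ generators. Iterating, we reach absolutely convergent sums. For $f = \mathbf{1}_\Pi$, only finitely many rational terms survive in the limit. For $\Pi = V$ the argument is the same, with no boundary terms.
\end{proof}

\subsection{Theta Kernels}
Let $E$ be an oriented Euclidean vector bundle of rank $k$, with a metric connection $\nabla$ of curvature $R$. The Mathai--Quillen form $\Tbf$ \cite{MQ86} is the closed $k$-form on $E$ with leading term $e^{-\pi |s|^2} \nabla s_1 \wedge \dots \wedge \nabla s_k$, whose other terms arise by replacing pairs $\nabla s_i \wedge \nabla s_j$ with $R_{ij}/2\pi$. For a section $s$ put $\varphi(s) = s^* \Tbf$, so that $\varphi(0)$ is the Euler form $e = \Pf(R/2\pi)$. Away from the zeros of $s$, define a $(k-1)$-form by
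$$
\int_\sigma \xi(s) = \int_{[1, \infty) \times \sigma} (ts)^* \Tbf.
$$
If $\Delta$ is a $k$-simplex and $s$ has no zeros on $\partial\Delta$, Stokes' theorem gives
\begin{equation}
\label{eq:stokes}
\int_\Delta \varphi(s) = \deg(s, \Delta) - \int_{\partial \Delta} \xi(s), \qquad \deg(s, \Delta) \in \Zb.
\end{equation}
The limit $\psi = \lim_{\eps \to 0} \xi(\eps s)$ is the angular form on $E \setminus 0$. It has integral $1$ on each sphere, and $d\psi = -e$.

Consider a quadratic space with form $Q$ of signature $(p, k)$. Let $E$ be the tautological bundle over its space of negative $k$-planes, with metric $-4Q$. Each vector $X$ projects to a section, and $e^{-2\pi Q(X)} \varphi(X)$ is the Kudla--Millson form up to a constant \cite{KM90, Br24}. Its coefficients arise from the Gaussian by $k$ creation operators in positive directions, so they have weight $\frac{p+k}{2}$ in the Weil representation. The coefficients of
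\begin{equation}
\label{eq:xidot}
e^{-2\pi Q(X)} \tfrac{d}{dt} \xi(tX) \big|_{t = 1}
\end{equation}
arise by $k-1$ positive creation operators and one negative one. They have weight $\frac{p+k}{2} - 2$ and polynomial degree at most $k$.

The chains we integrate over exist because of two vanishing theorems.
\begin{enumerate}[(V1)]
\item If $\Gamma \subset \SL_n(\Qb)$ is a congruence subgroup and $F$ is a nontrivial irreducible algebraic representation, then $H^j(\Gamma, F) = 0$ for $j \le n-2$ \cite[\S 1]{LS19}.
\item If $\Gamma$ is a lattice in a connected simple Lie group $G$ with finite center, then $H^j_c(G, \Cb) \cong H^j(\Gamma, \Cb)$ for $j$ less than the real rank \cite[Theorem C]{BS23}.
\end{enumerate}
For $G = \SO(p, 2m)^0$ with $p > 2m$, the compact dual has no cohomology in odd degrees. So (V2) gives $H_{2m-1}(\Gamma, \Qb) = 0$.

\section{A Special Function}
\label{sec:special}
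This section shows that one function $\kappa$ arises from both $\GL_n(\Rb)$ and $\SO_{2m}(\Cb)$. For $\nu \in \Cb \setminus [0, \infty)$, let $-\kappa_1(\nu)$ be the integral of $2e^{-2\pi|z|^2} d\Re z \wedge d\Im z$ over the chain
$$
[1, \infty) \times \Rb_+ \ni (t, \rho) \mapsto t(\rho - \nu/\rho).
$$
This chain tends to a half-plane as $\nu$ approaches the positive axis, so $\kappa_1(\nu \pm i0) = \mp \frac12$ there. Computing the flux through its boundary gives
\begin{equation}
\label{eq:dkappa}
d\kappa_1 = 2 e^{4\pi \Re \nu} \big( K_0(4\pi|\nu|) \, d\Im\nu + |\nu| K_1(4\pi|\nu|) \, d\arg \nu \big).
\end{equation}
Define
$$
\kappa := \Rc^{m-1} \kappa_1, \qquad \Rc := (1 - \partial_\nu/4\pi)(1 - \partial_{\bar\nu}/4\pi).
$$
Since $\kappa_1$ is odd under $\nu \mapsto \bar\nu$ and \eqref{eq:dkappa} is smooth on $\Cb^\times$, we again have $\kappa(\nu \pm i0) = \mp\frac12$ for $\nu > 0$. We set $\kappa(\nu) = -\frac12$ for such $\nu$. Let $\Ec = \nu \partial_\nu + \bar\nu \partial_{\bar\nu}$ and
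$$
Y_m(z) := \frac{\Im z}{1 + |z|^2} \left( \frac{(z-i)(\bar z - i)}{1 + |z|^2} \right)^{m-1}.
$$
This is a spherical harmonic of degree $m$ on the Riemann sphere.

\begin{prop}
\label{prop:kappa}
The function $\kappa$ is the unique smooth function $f$ on $\Cb \setminus [0, \infty)$ with the following properties.
\begin{enumerate}
\item $f(v\nu) \to 0$ as $v \to \infty$.
\item $f(\nu + i0) - f(\nu - i0) = -1$ for $\nu > 0$.
\item The Fourier transform of $|\nu|^{2m-2} e^{-4\pi\Re\nu} \Ec f$ with respect to $\ebf(z\nu + \bar z\bar\nu)$ is a multiple of $(1 + |z|^2)^{-m} Y_m(z)$.
\end{enumerate}
\end{prop}

\begin{proof}
Properties (1) and (3) determine $f$ up to a scalar, which (2) fixes. Only (3) remains to be checked for $\kappa$. Equation \eqref{eq:dkappa} gives $\partial_\nu \partial_{\bar\nu} \kappa_1 = 2\pi(\partial_\nu + \partial_{\bar\nu}) \kappa_1$, which means $[\Ec, \Rc] \kappa_1 = 0$. As $[\Ec, \Rc]$ commutes with $\Rc$, we get
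$$
e^{-4\pi\Re\nu} \Ec\kappa = \Big(\frac12 - \frac{\partial_\nu}{4\pi}\Big)^{m-1} \Big(\frac12 - \frac{\partial_{\bar\nu}}{4\pi}\Big)^{m-1} \big( 2 \Im\nu \, K_0(4\pi|\nu|) \big).
$$
As a distribution, the right side has Fourier transform proportional to $(1 + |z|^2)^{m-2} Y_m$. Multiplying by $|\nu|^{2m-2}$ makes it an integrable function and applies a multiple of $(\partial_z \partial_{\bar z})^{m-1}$ to the transform.

Let $I_s$ be the principal series of $\SL_2(\Cb)$ with automorphy factor $|cz + d|^{-2s}$. Its $\mathrm{SU}(2)$-types are $(1 + |z|^2)^{-s}$ times the spaces of spherical harmonics. By Bol's identity, $(\partial_z \partial_{\bar z})^{m-1}$ intertwines $I_{2-m}$ with $I_m$. Schur's lemma now gives (3).
\end{proof}

\subsection{The Linear Case}
Let $\Cc$ be the cone of self-adjoint maps $S: V \to V$ with $S[x] := \langle Sx, x \rangle$ positive definite. The group $\GL(V)$ acts on it by $S \mapsto gSg^*$. For a polynomial $P$ on $V$ and $w = x + iy \in V \otimes_\Rb \Cb$, define a closed $n$-form on $\Cc$ by
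$$
\omega^P(w) := P(p) \, \ebf(\langle p, w \rangle) \, dp, \qquad p = iS\bar w,
$$
where $dp$ is the self-dual volume form. Put
$$
\Phi^P(a, y) := \int_V \omega^P(x + iy) \, \ebf(-\langle a, x + iy \rangle) \, dx.
$$
Give the bundle $\Cc \times V$ the metric $\frac12 S^{-1}[s]$ and the connection $\nabla = d - \frac12 dS \, S^{-1}$, whose curvature is $-\frac14 (dS \, S^{-1})^2$. Let $s = 2Sy - a$ and shift $x$ by $-\frac i2 S^{-1} a$. This gives
$$
\Phi^1(a, y) = e^{-\frac\pi2 S^{-1}[s]} \int_V e^{-2\pi S[x]} \bigwedge (\nabla s + i \, dS \, x) \, dx = \varphi(2Sy - a),
$$
the last step being Wick's formula. Since $\omega^P = P(\partial_w/2\pi i) \, \omega^1$, we have
$$
\Phi^P(a, y) = P(a - \partial_y/4\pi) \, \varphi(2Sy - a).
$$
Define $\xi^P(a, y)$ in the same way, with $\xi$ in place of $\varphi$. Let $\Cc_K \subset \Cc$ consist of the maps $x \mapsto (t_0 \bar x_0, t_1 x_1, \dots, t_r x_r)$, oriented by $dt_0 \wedge \dots \wedge dt_r$.

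\begin{prop}
\label{prop:linear}
Let $P = \Nm^{m-1}$. If $\Nm(ay) \neq 0$ and $a_0y_0 \notin \Rb_+$, then
$$
-\int_{\Cc_K} \xi^P(a, y) = \Nm(a)^{m-1} \, \kappa(a_0 y_0) \prod_{j=1}^r \frac{\sgn a_j + \sgn y_j}{2}.
$$
\end{prop}

\begin{proof}
The connection is flat over $\Cc_K$. With $\rho_j = \sqrt{2t_j}$, the section has orthonormal parallel coordinates $\sqrt2(\rho_0 \bar y_0 - a_0/\rho_0)$ and $\rho_j y_j - a_j/\rho_j$. For $P = 1$, the integral over $t_j$ gives the $j$-th factor of the product, and the remaining double integral is $-\kappa_1(a_0y_0)$. Now apply $P(a - \partial_y/4\pi)$.
\end{proof}

\subsection{The Orthogonal Case}
Let $Q(X) = \sum X_i^2$ on $\Cb^{2m}$ and $\Db = \SO_{2m}(\Cb)/\SO(2m)$. A point of $\Db$ is a real form $E \subset \Cb^{2m}$ on which $Q$ is positive definite, and it defines a Hermitian norm $\|X\|$. The space $iE$ is a negative $2m$-plane for $2\Re Q$, and we identify it with $E$. In this way $\varphi(X)$ and $\xi(X)$ are forms on $\Db$.

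Write the trivial connection on $E \otimes \Cb = \Cb^{2m}$ as $\nabla + i\vartheta$. Then $\nabla + it\vartheta$ has curvature $(1 - t^2)\vartheta^2$. The transgression of the Euler form from $t = 0$ to $t = 1$ is therefore $i\mu$, where
$$
\mu = \frac{m}{(2\pi)^m} \int_0^1 (1 - t^2)^{m-1} dt \cdot \Pf(\vartheta, \vartheta^2, \dots, \vartheta^2).
$$
Let $\beta$ be a nonzero real multiple of the product of the Borel forms of degrees $3, 7, \dots, 4m-5$ of the standard representation.

Suppose $Q(X) = \nu \neq 0$, and let $e_1 = X/\sqrt\nu$. The section defined by $e_1$ vanishes on the symmetric space $\Db_X$ of the stabilizer of $X$. Its derivative identifies the normal bundle with $e_1^\perp \subset E$. We orient $e_1^\perp$ so that $(e_1, e_1^\perp)$ is positive, and $\Db_X$ so that (normal, tangent) is positive. Neither the co-orientation nor the orientation of $\Db_X$ depends on the sign of $\sqrt\nu$. The form $\beta$ is a volume form on $\Db_X$. For a torsion-free cocompact lattice $\Gamma_X$ in the stabilizer, put $\vol(X) = \int_{\Gamma_X \backslash \Db_X} \beta$.

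\begin{prop}
\label{prop:orth}
With $\mathcal{W}(\rho) := \frac{(m-1)!}{2\pi} (-2/\rho)^{m-1} K_{m-1}(\rho)$, we have
\begin{align}
\int_{\Gamma_X \backslash \Db} e^{-\|X\|^2} \mu \wedge \beta &= \vol(X) \, \mathcal{W}(|\nu|), \label{eq:even} \\
-\int_{\Gamma_X \backslash \Db} \xi(X) \wedge \beta &= \vol(X) \, \kappa(\nu) \qquad \text{if } \nu \notin \Rb_+. \label{eq:odd}
\end{align}
\end{prop}

\begin{proof}
Identify the tangent space of $\Db$ with $\mathfrak{so}(2m)$ by $\vartheta$, so that $\mu$ and $\beta$ become bi-invariant forms on $\SO(2m)$. Let $\omega_S$ be the pullback under $g \mapsto ge_1$ of the volume form of total mass one on $S^{2m-1}$. The usual transgression of $e$ on $\SO(2m)$ is cohomologous to $-\omega_S$. It is given by the formula for $\mu$ with $t^2 - t$ in place of $1 - t^2$, so it equals $(-4)^{1-m}\mu$. Invariant forms of top degree are determined by their integrals. Hence
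$$
\mu \wedge \beta = -(-4)^{m-1} \, \omega_S \wedge \beta.
$$

The section $e_1$ has derivative $-\vartheta e_1$, so $-\omega_S$ is positive on the normal space. The sphere has volume $2\pi^m/(m-1)!$. Therefore, for an $\SO(2m)$-invariant function $\Psi$ on $\Cb^{2m}$,
\begin{equation}
\label{eq:orbital}
\int_{\Gamma_X \backslash \Db} \Psi(g^{-1}X) \, \mu \wedge \beta = \vol(X) \, \frac{(-4)^{m-1} (m-1)!^2}{\pi^{2m} |\nu|^{2m-2}} \, (Q_*\Psi)(\nu),
\end{equation}
where $Q_*\Psi$ is the density of the pushforward of $\Psi \, dX$ for Lebesgue measures. For $\Psi = e^{-\|X\|^2}$, the characteristic function of $Q_*\Psi$ is $\pi^{2m}(1 + |z|^2)^{-m}$. Thus
$$
Q_*\Psi = \frac{\pi^{2m}}{2\pi (m-1)!} (|\nu|/2)^{m-1} K_{m-1}(|\nu|),
$$
which proves \eqref{eq:even}.

By \eqref{eq:orbital}, the left side of \eqref{eq:odd} is $\vol(X) f(\nu)$ for some function $f$. We check the conditions of Proposition \ref{prop:kappa}. Condition (1) is clear. For (2), the section $e^{i\eps/2} e_1$ on $\Rb_\eps \times \Db$ vanishes transversally along $\{0\} \times \Db_X$, with index $+1$. By Stokes' theorem, $\int \xi \wedge \beta$ jumps by $\vol(X)$.

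For (3), apply \eqref{eq:orbital} to the form \eqref{eq:xidot}. It shows that $|\nu|^{2m-2} e^{-4\pi\Re\nu} \Ec f = Q_*\Psi$, where $\Psi$ has weight $2m-2$ and is the Gaussian times a polynomial of degree at most $2m$. The map
$$
\Psi \mapsto \int \Psi(X) \, \ebf\big(zQ(X) + \overline{zQ(X)}\big) \, dX
$$
intertwines the Weil representation of $\SL_2(\Cb)$ with $I_m$. So the image of $\Psi$ is $(1 + |z|^2)^{-m}$ times a sum of spherical harmonics of degree at most $m$ and weight $2m-2$. These are spanned by $Y_m$ and $Y_m (1 + |z|^2)/\Im z$, which are respectively odd and even under $z \mapsto \bar z$. Complex conjugation preserves the orientation of $iE$ and acts by $-1$ on the tangent space of $\Db$ at the base point. Since $\xi$ has odd degree, $\Psi(\bar X) = -\Psi(X)$. Hence only $Y_m$ occurs.
\end{proof}

\section{Two Real-Analytic Modular Forms}
For integral $\nu \gg 0$, put $c(\nu) := 2^r \sum_{\af \mid \nu} \alpha(\af) \Nm \af^{m-1}$, and let $c(\nu) = 0$ otherwise. We will construct two modular forms of weight $mn$ with non-holomorphic part
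$$
\mathcal{N}(\tau) := \sum_{\nu \gg 0} c(\nu) \, \kappa(v\nu_0) \, q^{\tr \nu}.
$$
A \emph{rational series} will mean a series in positive powers of some $q^{1/N}$ with rational coefficients.

Fix $\cf$ and let $P = \Nm^{m-1}$. Let $\Xc \subset \Cc$ be the locus $|\det S| = 1$, and identify $\Rb_+ \times \Xc$ with $\Cc$ by $(t, S) \mapsto t^{-2}S$. The flat $Y = \Xc \cap \Cc_K$ is identified with $\Rb^r$ by $h_j = \frac12 \log(t_j/t_0)$. The group $U$ acts on it by translations through
$$
\Log: V^+ \to \Rb^r, \qquad \Log x = (\log(x_j/|x_0|))_j.
$$
Let $B \subset Y$ be a fundamental parallelepiped centered at $0$.

Let $\Gamma_1 \supset U$ be the congruence subgroup of $\SL(V)$ that preserves $\phi$, $\Lambda$, $\lf\Lambda$ and, under the dual action, $\cf$. By (V1), there is a finite sum $\Sigma = \sum_i \Delta_i \otimes P_i$ with $\partial\Sigma = B \otimes P$ in the $\Gamma_1$-coinvariants. Here the $\Delta_i$ are $(n-1)$-simplices in $\Xc$, and the $P_i$ are rational homogeneous polynomials of degree $n(m-1)$. With our orientations, $\partial(\Rb_+ \times \Sigma) = (U \backslash \Cc_K) \otimes P$. The function
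$$
F(w) := \sum_i \int_{\Rb_+ \times \Delta_i} \omega^{P_i}(w)
$$
is smooth for $w \neq 0$. Rescaling $S$ shows that $F(zw) = z^{-mn} F(w)$ for $z \in \Cb^\times$.

Let $\check\phi$ be the periodic function on a lattice in $K$ for which Poisson summation reads $\sum_d \check\phi(d) f(d) = \sum_a \phi(a) \hat f(a)$. Like $\phi$, it vanishes at $0$ and has mean zero. Define
$$
\Gc(\tau) := \sum_\cf \sum_{b \in \cf} \sum_d \check\phi(d) F(b\tau + d),
$$
where $\check\phi$ and $F$ depend on $\cf$. The series converges absolutely for $m \ge 3$. For $m = 2$, summation by parts shows that the iterated sum equals the limit with any smooth cutoff. In both cases $\Gc$ has moderate growth and transforms with weight $mn$ under a congruence subgroup of $\SL_2(\Zb)$.

\begin{prop}
\label{prop:G}
Let $J = \sum_\cf \sum_d \check\phi(d) F(d)$. Then $\Gc - J - \mathcal{N}$ is a rational series.
\end{prop}

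\begin{proof}
Poisson summation in $d$ gives
$$
\Gc(\tau) - J = \sum_\cf \sum_{a, b \neq 0} \phi(a) \, q^{\langle a, b \rangle} \sum_i \int_{\Rb_+ \times \Delta_i} \Phi^{P_i}(a, vb).
$$
For fixed $\langle a, b \rangle$, the integrands decay exponentially in $t^2|a|^2 + t^{-2}|b|^2$. The zeros of $2vSb - a$ project to a submanifold of $\Xc$ of codimension $n-1$. It is independent of $v$, and it is empty unless $\langle a, b \rangle > 0$. If it misses $\partial\Delta_i$, the degree in \eqref{eq:stokes} is locally constant in $y$. The integral over $\Rb_+ \times \Delta_i$ is then an integer multiple of $P_i(a)$ minus the boundary integral of $\xi^{P_i}$.

These submanifolds meet $B$ only if $a_0b_0 > 0$. To handle this case, deform $B$ to a $U$-cycle $B'$ in general position. Up to a homotopy, $\Sigma = \Sigma_0 + \Sigma_1$, where $\Sigma_0$ is a $U$-chain from $B'$ to $B$ and $\Sigma_1$ is in general position. On $\Sigma_0$, replace $b_0$ by $e^{i\eps}b_0$ with $\eps > 0$ small and generic. This commutes with $U$, so all boundary terms cancel as $\eps \to 0$, except those on $U \backslash \Cc_K$. The degree terms have bounded denominators, so their limit is rational.

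The terms on $U \backslash \Cc_K$ unfold, and Proposition \ref{prop:linear} turns them into
$$
\sum_\cf \sum_{\substack{(a, b) \bmod U \\ ab \gg 0}} \alpha(a\cf) \Nm(a\cf)^{m-1} \kappa(v a_0b_0) \, q^{\tr(ab)}.
$$
Each ideal equals $a\cf$ for exactly one pair $(\cf, a \bmod U)$ with prescribed signs of $a$. So this sum is $\mathcal{N}$.
\end{proof}

The next proof uses the acyclicity of a torus bundle, as in the construction of the topological polylogarithm \cite{BKL18}.

\begin{prop}
\label{prop:const}
We have $J \equiv A/2\pi \pmod \Qb$.
\end{prop}

\begin{proof}
We compute the contribution $J_\cf$ of one $\cf$ in four steps.

\emph{Step 1.} By Poisson summation, $J_\cf = \sum_i \int_{\Rb_+ \times \Delta_i} \sum_a \phi(a) \Phi^{P_i}(a, 0)$. By Cartan's formula, a $y$-derivative of $\varphi(2Sy - a)$ is $d$ of the pullback of a contraction of $\Tbf$. Expanding $P_i(a - \partial_y/4\pi)$, we find
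$$
\Phi^{P_i}(a, 0) = P_i(a) \varphi(-a) + d\chi^{P_i}(a).
$$
Here $\chi^{P_i}(a)$ is a Schwartz function of $a$, and it is $\GL(V)$-equivariant up to the sign of the determinant. The sums $\sum_a \phi(a) \chi^{P_i}(a)$ decay rapidly at both ends of $\Rb_+$. The reflection of $\Cb$ fixing $a_0$ fixes $a$, $P$ and each point of $\Cc_K$, so $\chi^P(a)$ vanishes on $\Cc_K$. Hence the exact terms contribute nothing.

The integral of $\varphi(-a)$ over $t \ge \eps$ is $(-1)^n \xi(\eps a)$. Letting $\eps \to 0$ in Proposition \ref{prop:sum}, we obtain
\begin{equation}
\label{eq:J1}
(-1)^n J_\cf = \sum_i {\sum_a}^* \phi(a) P_i(a) \int_{\Delta_i \times \{a\}} \psi.
\end{equation}

\emph{Step 2.} Consider the complex $(C_*(\Xc \times V) \otimes \Pc)_{\Gamma_1 \ltimes \Lambda}$ of smooth singular chains, and its analogue for $Y$ and $U$. An element $\sigma \otimes \varpi$ stands for $\sum_{x \in \Lambda} \varpi(x)(\sigma + x)$. Some element of $\Lambda$ acts on $\Pc$ without the eigenvalue $1$, so $H_*(\Lambda, \Pc) = 0$. Both complexes are therefore acyclic.

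Let $\gamma$ be a $\Gamma_1$-invariant or $U$-invariant cochain such that each function $x \mapsto \gamma(\sigma + x)$ is tame. We set
$$
\langle \sigma \otimes \varpi, \gamma \rangle := {\sum_x}^* \varpi(x) \gamma(\sigma + x).
$$
Then \eqref{eq:J1} is $\langle \hat\Sigma, \psi \rangle$ for a chain $\hat\Sigma$ with boundary
$$
\mathbf{z} = \sum_a \phi(a) P(a) \, B \times \{a\}.
$$
By acyclicity, $\mathbf{z} = \partial \mathbf{y}$ for a chain $\mathbf{y}$ over $Y$, and $\hat\Sigma - \mathbf{y} = \partial\mathbf{w}$. By general position, we may assume that all $(n-1)$-simplices involved miss $\Xc \times \Lambda$. Now $\langle \partial\mathbf{w}, \psi \rangle + \langle \mathbf{w}, e \rangle$ is a finite rational combination of intersection numbers with $\Xc \times \{0\}$. Also $\langle \mathbf{w}, e \rangle = 0$, because $e$ is invariant under translations. Hence
$$
(-1)^n J_\cf \equiv \langle \mathbf{y}, \psi \rangle \pmod \Qb.
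$$

\emph{Step 3.} We may change $\psi$ by $d\gamma$ whenever $\gamma$ is $U$-invariant, homogeneous, and zero on all leaves $Y \times \{a\}$. Over $Y$, the form $\psi$ is pulled back from a sphere $S^{r+1}$ by the map sending $(h, x)$ to the ray through $(x_0, (e^{-h_j}x_j)_j)$. Let $\rho$ be an $r$-form on $\Rb^r$ of integral one, supported near $0$. Pull it back by $\Log x - h$ and extend it by zero. Put
$$
\psi_1 = \frac{d\arg x_0}{2\pi} \wedge \rho, \qquad \psi_2 = \frac{d\theta}{2\pi} \wedge \rho,
$$
where $d\theta$ denotes the smooth form $d\arg x_0 - \sum \lambda_j \, dx_j/x_j$.

Both $\psi$ and $\psi_1$ come from forms of integral one on the sphere, and the group $\mathrm{O}(2)$ acting on $x_0$ multiplies them by the determinant. Their difference has a primitive with the same symmetry. This primitive vanishes on leaves, since each leaf is fixed pointwise by a reflection.

Next, $H^r_c(\Rb^{r+1}) = 0$. So $\rho = d\gamma_j$ with $\gamma_j$ compactly supported in the hemisphere $x_j > 0$. Then $\psi_2 - \psi_1$ has the primitive $\frac{1}{2\pi} \sum_j \lambda_j \frac{dx_j}{x_j} \wedge \gamma_j$, which also vanishes on leaves. Thus $\langle \mathbf{y}, \psi \rangle = \langle \mathbf{y}, \psi_2 \rangle$ for every choice of $\rho$.

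\emph{Step 4.} Put $\Log' x = \Log u$ for $x \in u\Dc$, so that $\Log - \Log'$ is bounded. Take the simplices of $\mathbf{y}$ affine, with vertices in $\Qb\Log U \times K$. Fix a large constant, and call a simplex \emph{near} if $|\Log x - h|$ is at most this constant at one of its points. The translates of the simplices of $\mathbf{y}$ stay away from $x = 0$. After subdividing, every near translate therefore lies in $Y \times V^+$, and $\Log x - h$ varies on it by at most $1$.

Let $\sigma$ be such a translate, or one of its faces, with vertices $(h^{(i)}, x^{(i)})$. Let $\theta_\sigma$ be a continuous branch of $\theta$ on $\sigma$. We have three simplices in $\Rb \times \Rb^r$:
\begin{itemize}
\item the image $\sigma_1$ of $\sigma$ under $(\theta_\sigma, \Log x - h)$;
\item the affine simplex $\sigma_2$ with vertices $(\theta_\sigma(x^{(i)}), \Log' x^{(i)} - h^{(i)})$;
\item the affine simplex $\sigma_3$ with vertices $(\theta(x^{(i)}), \Log' x^{(i)} - h^{(i)})$.
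\end{itemize}
Let $T_j(\sigma) = \frac{1}{2\pi} \int_{\sigma_j} d\theta \wedge \rho$, so that $T_1(\sigma) = \int_\sigma \psi_2$. We set these cochains, and the primitives below, equal to zero on simplices that are not near. This is compatible with boundaries, because on such faces of a near simplex the integrals vanish anyway.

Only finitely many points $\Log' x^{(i)} - h^{(i)}$ occur. Choose $\rho$ symmetric about a generic point of $\Qb \Log U$, with support missing the convex hull of any $r$ of them. The integral of $\theta\rho/2\pi$ over a face of $\sigma_2$ or $\sigma_3$ is then $0$, or $\pm$ the value of the affine function $\theta/2\pi$ over that point. So it is a rational combination of the values of $\theta/2\pi$ at the vertices.

It follows that $T_2 - T_3$ is rational. Apart from finitely many translates, its value on $\sigma + x$ depends only on the cells containing the vertices. By Proposition \ref{prop:sum}, $\langle \mathbf{y}, T_2 - T_3 \rangle \in \Qb$.

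The straight-line homotopy from $\sigma_1$ to $\sigma_2$ writes $T_1 - T_2$ as the coboundary of a $U$-invariant cochain. This cochain is tame, as it is a symbol once the cells of the vertices are fixed. It vanishes on leaves, where $\theta$ is constant. Finally, $T_3$ is the coboundary of the tame cochain $\sigma \mapsto \frac{1}{2\pi} \int_{\sigma_3} \theta\rho$, and $\int_B \rho(\Log' a - h) = (-1)^r \mathbf{1}_\Dc(a)$. Therefore
$$
\langle \mathbf{y}, \psi_2 \rangle \equiv \frac{(-1)^r}{2\pi} {\sum_{a \in \Dc}}^* \phi(a) P(a) \theta(a) \pmod \Qb.
$$
Since $n \equiv r \pmod 2$, summing over $\cf$ completes the proof.
\end{proof}

We turn to the second form. Choose a quadratic space $(W, Q)$ over $K$ of dimension $2m$ with character $\eta$, positive definite at the real places and isotropic at the finite ones. The first condition is compatible with $\eta$ by \eqref{eq:parity}. The second is automatic for $m \ge 3$. For $m = 2$ it is automatic wherever $\eta_v \neq 1$, and we adjust the Hasse invariant at one such place.

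For a torsion-free congruence subgroup $\Gamma \subset \mathrm{Spin}(W)$, the quotient $M = \Gamma \backslash \Db$ is compact. The factors of $\beta$ come from primitive cohomology classes of $\SL(K)$. Since $K_{4j-1}(K)$ has rank one \cite{Borel74}, each factor is a real multiple of a rational class. We scale $\beta$ so that its class is rational. Then $\vol(X) \in \Qb$ for $0 \neq X \in W$, where $\Gamma_X$ is the stabilizer in $\Gamma$.\begin{prop}
\label{prop:match}
For $\Gamma$ small enough, there is a $\Gamma$-invariant, $\Qb$-valued Schwartz function $\phi'$ on $W(\mathbb{A}_f)$ such that
\begin{equation}
\label{eq:match}
\sum_{X \in \Gamma \backslash W, \; Q(X) = \nu} \phi'(X) \vol(X) = c(\nu) \quad \text{for all } \nu \gg 0.
\end{equation}
It satisfies $\phi'(0) \int_M \mu \wedge \beta = L_\alpha'(1-m)/4\pi$.
\end{prop}

\begin{proof}
For $\phi' = \otimes \phi'_v$, the left side of \eqref{eq:match} is a nonzero constant times
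$$
\Nm(\nu)^{m-1} \prod_{v \nmid \infty} (Q_*\phi'_v)(\nu).
$$
This follows from \eqref{eq:orbital}, strong approximation, and Siegel's mass formula for the spin group, which holds because $\dim W \ge 4$ (see \cite{BR95}). Write $c = 2^r \prod_v c_v$. Since $\prod_{v \nmid \infty} \eta_v(\nu) = 1$, we need $Q_*\phi'_v$ to be a nonzero multiple of $\eta_v |\cdot|_v^{m-1} c_v$.

At almost all $v$, this is the classical density formula for a self-dual lattice. At the other places, the required function is locally constant on $K_v^\times$ and has bounded support. Near $0$ it is a linear combination of $1$ and $\eta_v|\cdot|_v^{m-1}$. Every such function is a pushforward, for the following reasons. The map $Q: W_v \setminus 0 \to K_v$ is a surjective submersion, which gives all Schwartz functions. If $\phi_v'(0) \neq 0$, the Fourier transform of $Q_*\phi'_v$ is a nonzero multiple of $\eta_v|\cdot|_v^{-m}$ near infinity. By Tate's local functional equation, this gives the term $\eta_v|\cdot|_v^{m-1}$.

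So \eqref{eq:match} has a complex solution. It is a linear system with rational coefficients, so it has a rational solution.

For $t \in \Rb_+^{r+1}$, put $\Nm t = t_0^2 t_1 \cdots t_r$ and $c_0 = \phi'(0) \int_M \mu \wedge \beta$. By \eqref{eq:even},
$$
\int_M \sum_{X \in W} \phi'(X) e^{-t_0 \|X_0\|^2 - \sum t_j Q(X)_j} \mu \wedge \beta = c_0 + \sum_{\nu \gg 0} c(\nu) \mathcal{W}(t_0|\nu_0|) e^{-\sum t_j \nu_j}.
$$
This function is $U$-invariant. Up to rapidly decaying terms, it equals $c_0$ as $\Nm t \to \infty$, and by Poisson summation it equals a multiple of $\Nm t^{-m}$ as $\Nm t \to 0$. Subtract $c_0$ and integrate against $\Nm t^s \, d\log t_0^2 \prod_j d\log t_j$ over $\Rb_+^{r+1}/U$. The result has residue $-c_0R_U$ at $s = 0$, where $R_U$ is the regulator of $U$. By unfolding, it equals
$$
\frac{(-1)^{m-1}(m-1)!}{4\pi} \, 4^s \, \Gamma(s + 1 - m) \Gamma(s)^{r+1} \cdot \frac{2^r}{h^+} \sum_\chi L(s, \chi) L_{\alpha\chi}(s + 1 - m),
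$$
where $\chi$ runs over the $h^+$ characters of the narrow class group.

The first factor is asymptotic to $s^{-r-2}/4\pi$. If $\chi \neq 1$ is odd at $j$ real places, the two $L$-functions vanish to orders at least $r + 1 - j$ and $j + 1$. Such $\chi$ contribute no pole. The class number formula gives $2^r \zeta_K(s)/h^+ \sim -R_U s^r$. So the residue is $-R_U L'_\alpha(1-m)/4\pi$.
\end{proof}

Let $C$ be a rational $(2m-1)$-cycle on $M$ homologous to the current $[\beta]: \omega \mapsto \int_M \omega \wedge \beta$. Let $\hat e \in H^{2m-1}(M, \Cb/\Qb)$ be the Cheeger--Simons Euler class of the flat bundle $\Cb^{2m}$ \cite{CS85}.

\begin{prop}
\label{prop:F}
For $\Gamma$ small enough, there is a real-analytic modular form $\Fc$ of weight $mn$ and moderate growth, and a number $J' \equiv \phi'(0) \Re \hat e(C) \pmod \Qb$, such that $\Fc - J' - \mathcal{N}$ is a rational series.
\end{prop}

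\begin{proof}
The rational quadratic space $(W, \tr Q)$ has signature $(2mn - 2m, 2m)$, and its symmetric space $\Db'$ contains $\Db$. After shrinking $\Gamma$ and dividing $\phi'$ by the index, $\Gamma$ maps into a torsion-free congruence subgroup $\Gamma' \subset \SO(2mn - 2m, 2m)^0$ that preserves $\phi'$. By (V2), $C = \partial\Sigma'$ for a rational chain $\Sigma'$ in $\Gamma' \backslash \Db'$. Choose a real current $T$ on $M$ with $\partial T = [\beta] - C$, and put
$$
\Fc(\tau) := \int_{\Sigma' + T} \sum_{X \in W} \phi'(X) \, \varphi(\sqrt v X) \, q^{\tr Q(X)}.
$$
This is a Kudla--Millson theta series paired with a compactly supported current. So it has moderate growth and weight $mn$ for a congruence subgroup.

On $\Db$ we have $e = -i \, d\mu = 0$, as invariant forms are closed. The term $X = 0$ is therefore $J' = \phi'(0) \int_{\Sigma'} e$. The variation formula for differential characters \cite{CS85} gives
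\begin{equation}
\label{eq:ehat}
\hat e(C) \equiv \int_{\Sigma'} e + i \int_M \mu \wedge \beta \pmod \Qb.
\end{equation}

We treat the terms $X \neq 0$ as in Proposition \ref{prop:G}. This time we perturb $X_0$ to $e^{i\eps}X_0$, which commutes with $\Gamma$. By \eqref{eq:stokes}, the chain $\Sigma'$ contributes a rational series and the boundary terms $-\int_C \xi$. Since $\varphi = -d\xi$ on $M$ after the perturbation, $T$ changes these into $-\int_M \xi \wedge \beta$. Their sum unfolds to $\mathcal{N}$ by \eqref{eq:odd} and \eqref{eq:match}.
\end{proof}

Fix an embedding $H \subset \Cb$ extending $x \mapsto x_0$, and let $\iota$ be the nontrivial automorphism of $H/K$. The Cheeger--Simons class $\chh_m \in H^{2m-1}(\GL(\Cb), \Cb/\Qb)$ of the $m$-th Chern character is additive in direct sums. It therefore factors through the indecomposable quotient $K_{2m-1}(\Cb) \otimes \Qb$ of $H_{2m-1}(\GL(\Cb), \Qb)$. We can now prove the main result.

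\begin{thm}
\label{thm:main}
Let $K$ be a number field of degree at least $3$ with exactly one complex place. Let $m \ge 2$, and let $H/K$ be a quadratic extension whose character $\eta$ satisfies \eqref{eq:parity}. Then there is a unique $\zf \in K_{2m-1}(H) \otimes \Qb$ with $\iota\zf = -\zf$ and
$$
\hat L(1-m, \eta) \equiv 2\pi i \, \chh_m(\zf) \pmod{2\pi i \Qb}.
$$
In particular, the class of $\hat L(1-m, \eta)$ in $\Cb/2\pi i\Qb$ is independent of the choices made in Section \ref{sec:setup}.
\end{thm}

\begin{proof}
By Propositions \ref{prop:G} and \ref{prop:F}, the difference $f = \Fc - \Gc$ is a holomorphic modular form of weight $mn$ on a congruence subgroup. Its constant term is $J' - J$, and its other coefficients are rational. For $\sigma \in \mathrm{Aut}(\Cb)$, the modular form $f^\sigma - f$ is constant and has positive weight, so it vanishes. Thus $J' \equiv J \pmod \Qb$. Propositions \ref{prop:const} and \ref{prop:match}, together with \eqref{eq:ehat} and \eqref{eq:Lhat}, now give
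\begin{equation}
\label{eq:final}
\phi'(0) \, \hat e(C) \equiv \frac{A}{2\pi} + \frac{i L'_\alpha(1-m)}{4\pi} = -\frac{\epsilon(1-m)}{2\pi i} \, \hat L(1-m, \eta) \pmod \Qb.
\end{equation}

The even Clifford algebra of $W$ has center $H$. Left multiplication on it defines a homomorphism $\Gamma \to \GL(H)$, under which $C$ gives a class $\zf_0 \in K_{2m-1}(H) \otimes \Qb$. At the two embeddings of $H$ extending $x \mapsto x_0$, this representation becomes $2^{m-1}$ copies of the half-spin representations $S^+$ and $S^-$ respectively. Since $\mathrm{ch}_m(S^+) - \mathrm{ch}_m(S^-) = \pm e$, we get
$$
\chh_m(\zf_0 - \iota\zf_0) = \pm 2^{m-1} \hat e(C).
$$
By \eqref{eq:final}, a rational multiple $\zf$ of $\zf_0 - \iota\zf_0$ has the required properties.

The $(-1)$-eigenspace of $\iota$ on $K_{2m-1}(H) \otimes \Qb$ is one-dimensional by \cite{Borel74} and \eqref{eq:parity}. As $L'(1-m, \eta) \neq 0$, the real part of the formula already determines $\zf$. This proves uniqueness and independence of the choices.
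\end{proof}

\begin{rmk}
Let $\zf'$ be any nonzero class in this eigenspace, and write $2\pi i \, \chh_m(\zf') = x + iy$. The theorem says that $L'(1-m, \eta)/2x$ is rational and that
$$
\Im \hat L(1-m, \eta) \equiv \frac{L'(1-m, \eta)}{2x} \, y \pmod{2\pi\Qb}.
$$
So the Chern--Simons invariant $y$ can be computed modulo $2\pi\Qb$ from the Borel regulator $x$ and a Shintani $L$-function.
\end{rmk}

\end{document}
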